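# Finiteness of the saturated de Rham–Witt complex and integral rigid cohomology

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be a perfect field of characteristic $p$. We prove that the truncations of the saturated de Rham–Witt complex of Bhatt–Lurie–Mathew are coherent on every $k$-scheme of finite type. On every proper $k$-scheme, its cohomology is finitely generated over $W(k)$ and becomes rigid cohomology after inverting $p$. This gives a finitely generated integral $p$-adic cohomology theory for all proper varieties, without resolution of singularities. We also extend the theorem of Berthelot–Bloch–Esnault from slopes in $[0,1)$ to all slopes.

## 1. Introduction

Throughout, $k$ is a perfect field of characteristic $p>0$, $W=W(k)$ and $K=W[1/p]$. A *variety* is a separated $k$-scheme of finite type, not necessarily reduced or irreducible. We write $\Phi$ for maps induced by the absolute Frobenius.

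### 1.1. The problem

Rigid cohomology is finite-dimensional for every variety. Unlike $\ell$-adic cohomology, it is not constructed from a finitely generated integral theory. For smooth proper varieties, crystalline cohomology supplies one.

Caro and D'Addezio [CD] explain why the natural candidates fail on a smooth affine variety. The slope $<i-1$ part of $H^i_{\rm rig}$ dies in rational crystalline cohomology. The whole slope $<i$ part lies inside integral Monsky–Washnitzer cohomology modulo torsion, which explains the infinite generation found in [ES].

One is therefore led to look for lattices on a compactification. Without resolution of singularities, the compactification may be singular. The crystalline cohomology of a singular proper variety can again be infinitely generated [Bh14]. So the basic question is whether there is a finitely generated integral theory for *all proper varieties*.

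Bhatt, Lurie and Mathew [BLM] constructed a candidate, the saturated de Rham–Witt complex
$$\mathcal W\Omega^\bullet_X=\varprojlim_r\mathcal W_r\Omega^\bullet_X .$$
It receives a map $\gamma$ from the classical de Rham–Witt complex $W\Omega^\bullet_X$, and $\gamma$ is an isomorphism for smooth $X$. Illusie [Il21] raised the problems of its finiteness and of its relation to rigid cohomology. We solve both.

### 1.2. Results

**Theorem A.** *Let $R$ be a finitely generated $k$-algebra.*

1. *The kernel and cokernel of $\gamma\colon W\Omega^*_R\to\mathcal W\Omega^*_R$ are killed by a power of $p$.*
2. *Each $\mathcal W_r\Omega^n_R$ is a finitely generated $W_r(R)$-module, and it vanishes for $n>\dim R$.*

Put $R\Gamma_{\rm sat}(X)=R\Gamma(X,\mathcal W\Omega^\bullet_X)$. This is functorial in $X$ and has cup products. For smooth $X$ it is crystalline cohomology.

**Theorem B.** *Let $X$ be any proper variety.*

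1. *$R\Gamma_{\rm sat}(X)$ is a perfect complex of $W$-modules, with cohomology in degrees $[0,2\dim X]$.*
2. *There is a functorial, Frobenius-equivariant isomorphism*
$$R\Gamma_{\rm sat}(X)[1/p]\simeq R\Gamma_{\rm rig}(X/K).$$
3. *For all $i$ and $j$,*
$$H^i(X,W\Omega^j_X)[1/p]\cong H^i(X,\mathcal W\Omega^j_X)[1/p]\cong H^{i+j}_{\rm rig}(X/K)^{[j,j+1)},$$
*where the last term is the part with slopes in $[j,j+1)$.*
4. *Let $Z\subset X$ be closed and $U=X\setminus Z$. The fibre of $R\Gamma_{\rm sat}(X)\to R\Gamma_{\rm sat}(Z)$ is perfect. Statements (2) and (3) hold for cohomology relative to $Z$, with $R\Gamma_{{\rm rig},c}(U/K)$ in place of $R\Gamma_{\rm rig}(X/K)$.*

By Nagata's compactification theorem, (4) applies to every variety $U$. Theorems A and B follow from a descent theorem for the classical complex.

**Theorem C.** *For every $n$, the functor $X\mapsto R\Gamma_{\rm Zar}(X,W\Omega^n_X)[1/p]$ on varieties satisfies descent for all $h$-hypercovers.*

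In §6 we deduce a Grauert–Riemenschneider theorem for Witt forms of all degrees. We also obtain "Newton above Hodge" and an integral Künneth formula for arbitrary proper varieties.

### 1.3. What was known

- **Finiteness.** Coherence in degree $0$ follows from the identification of $\mathcal W_1\Omega^0_R$ with the seminormalization of $R$ [BLM]. Ogus [Og] proved coherence for ideally toroidal singularities. The vanishing above the dimension is due to Fernando [Fe]; we recover it.
- **Integral theories.** Ertl, Shiho and Sprang [ESS] construct a finitely generated theory for open and singular varieties, assuming strong forms of resolution of singularities. I know of no earlier unconditional theory for all proper varieties.
- **Slopes.** The case $j=0$ of Theorem B(3), including compact supports, is the theorem of Berthelot, Bloch and Esnault [BBE]. Berthelot [Be12] computed rigid cohomology using de Rham–Witt complexes with coefficients on a smooth ambient scheme.
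- **Descent.** For Theorem C with $n=0$, see [BBE] and [BS]. For general $n$, Ertl and Miller [EM] proved descent on regular varieties in cohomological degree $0$. They treated higher degrees assuming resolution.

One problem is not solved here. For non-proper $U$, I do not prove that the integral complex in Theorem B(4) is independent of the compactification. A canonical finitely generated theory for open varieties remains open.

### 1.4. Method

The proof has two steps.

First, we realize $W\Omega^n[1/p]$ as an eigenspace of an Adams-type operator on topological restriction homology $\mathrm{TR}[1/p]$. The latter satisfies cdh descent by results of Antieau–Mathew–Morrow–Nikolaus and Land–Tamme. Transfers and alterations then give Theorem C. Deducing descent for forms from descent for a noncommutative invariant is modelled on [CHSW]. The filtration of $\mathrm{TR}$ by derived de Rham–Witt forms appears in [DM].

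Second, completeness turns this rational statement into one with bounded denominators, which in turn forces integral finiteness. In a saturated complex, multiplication by $p^e$ embeds $\mathcal W_r$ into $\mathcal W_{r+e}$. For large $e$ it lands in the image of the classical complex, which is coherent.

## 2. Results that we use

### 2.1. The classical complex

For an $\mathbb F_p$-algebra $R$, write $W\Omega^*_R=\varprojlim_r W_r\Omega^*_R$. We use the following facts from [Il79, Chapters 0 and I].

We have $FV=VF=p$, and $\Phi=p^nF$ in degree $n$. Each $W_r\Omega^*_R$ is a quotient of $\Omega^*_{W_r(R)}$ and commutes with filtered colimits in $R$. The restriction map $W_{r+1}\Omega^n_R\to W_r\Omega^n_R$ is surjective, with kernel $V^r\Omega^n_R+dV^r\Omega^{n-1}_R$. By successive approximation, a surjection of rings therefore induces a surjection on $W\Omega^n$.

Suppose that $R$ is finitely generated over $k$. Then $W_r(R)$ is a finitely generated $W_r(k)$-algebra, so $W_r\Omega^n_R$ is a finite module over the Noetherian ring $W_r(R)$. Also $W\Omega^n_R=0$ for large $n$, and for $n>\dim R$ if $R$ is smooth.

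### 2.2. The saturated complex

A *saturated Dieudonné complex* is a $p$-torsion-free complex $M^*$ with a graded endomorphism $F$ such that $dF=pFd$ and $F$ maps $M$ isomorphically onto $d^{-1}(pM)$. It has an operator $V$, and by [BLM, §2.2]
$$FV=VF=p,\qquad FdV=d,\qquad Vd=p\,dV,\qquad F^rM=d^{-1}(p^rM). \tag{2.1}$$

Put $\mathrm{Fil}^rM=V^rM+dV^rM$ and $\mathcal W_rM=M/\mathrm{Fil}^rM$. The completion $\mathcal WM=\varprojlim_r\mathcal W_rM$ is saturated and has the same quotients $\mathcal W_r$. The projection $M/p\to\mathcal W_1M$ is a quasi-isomorphism, and $F$ induces isomorphisms $\mathcal W_1M^n\cong H^n(M/p)$ [BLM, §2.7].

By [BLM, §4.1],
$$\mathcal W\Omega^*_R=\mathcal W\,\mathrm{Sat}\big(\Omega^*_{W(R_{\rm red})}\big). \tag{2.2}$$
Here $\mathrm{Sat}(N)$ is the saturation of $N$. By its construction [BLM, §2.3], every $x\in\mathrm{Sat}(N)$ has some $F^sx$ in the image of $N$.

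The map $\gamma$ is the limit of natural maps $W_r\Omega^*_R\to\mathcal W_r\Omega^*_R$ of differential graded algebras under $W_r(R)$. It commutes with $V$, and it is an isomorphism for smooth $R$ [BLM, §4.4].

On a variety $X$, both $W_r\Omega^n$ and $\mathcal W_r\Omega^n$ define quasi-coherent $W_r\mathcal O_X$-modules [BLM, §5.2]. The transition maps are surjective. Thus on an affine variety $\operatorname{Spec}R$, the sheaves $W\Omega^n$ and $\mathcal W\Omega^n$ have global sections $W\Omega^n_R$ and $\mathcal W\Omega^n_R$ and no higher cohomology.

### 2.3. Topological restriction homology

Write $\mathrm{TR}=\varprojlim_r\mathrm{TR}^r$, where $\mathrm{TR}^r=\mathrm{THH}^{C_{p^{r-1}}}$. It has a natural endomorphism $V$, and there are natural fibre sequences [HM]
$$\mathrm{THH}_{hC_{p^r}}\to\mathrm{TR}^{r+1}\to\mathrm{TR}^r. \tag{2.3}$$

The functor $\mathrm{TR}$ is a localizing invariant of small stable $\infty$-categories [BM]. As in [LT], we do not require localizing invariants to commute with filtered colimits. They are evaluated on schemes through perfect complexes.

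**(T1)** (Hesselholt [He, Proposition 1.5.8 and Theorem B].) For commutative $\mathbb F_p$-algebras there are natural maps $W_r\Omega^n_R\to\pi_n\mathrm{TR}^r(R)$, compatible with restriction and $V$. They are isomorphisms when $R$ is smooth over a perfect field.

By filtered colimits, they are also isomorphisms for polynomial $\mathbb F_p$-algebras on any set of variables. In both cases $\pi_n\mathrm{TR}(R)=W\Omega^n_R$.

**(T2)** (Antieau–Mathew–Morrow–Nikolaus [AMMN, Theorem C].) Let $A\to A'$ be a map of connective associative $\mathbb F_p$-algebras in spectra that is an isomorphism on $\pi_0$. Then $\mathrm{TR}(A)[1/p]\to\mathrm{TR}(A')[1/p]$ is an equivalence.

Indeed, $A\to A'$ is a quasi-isogeny of spectra because all its homotopy groups are killed by $p$. The cited theorem says that $\mathrm{THH}(A)\to\mathrm{THH}(A')$ is then a quasi-isogeny for the cyclotomic $t$-structure. The homotopy objects of that $t$-structure are the groups $\pi_n\mathrm{TR}$ [AN].

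**(T3)** (Land–Tamme [LT, Theorem E and Appendix A].) Let $E$ be a localizing invariant such that $E(A)\simeq E(\pi_0A)$ for all connective associative ring spectra $A$. Then $E$ takes Nisnevich squares and abstract blow-up squares of varieties to cartesian squares.

### 2.4. Topologies

The cdh topology is generated by Nisnevich squares and abstract blow-up squares. The $h$-topology is generated by Zariski covers and proper surjections.

**(D1)** ([Vo]; see also [CHSW, §3].) Let $E$ be a presheaf of spectra on varieties with $E(\varnothing)=0$, taking both kinds of squares to cartesian squares. Then $E$ is a cdh sheaf, and there is a convergent spectral sequence
$$H^s_{\rm cdh}(X,a_{\rm cdh}\pi_tE)\Rightarrow\pi_{t-s}E(X),$$
where $a_{\rm cdh}$ denotes sheafification.

**(D2)** (Gabber–Kelly [GK].) Let $G$ be an abelian presheaf on varieties. Then $a_{\rm cdh}G=0$ if $\varinjlim_{A\subset O}G(\operatorname{Spec}A)=0$ for every henselian valuation ring $O$ over $k$. The colimit runs over finitely generated $k$-subalgebras.

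**(D3)** (de Jong [dJ].) Every integral variety receives a proper surjection from a smooth variety of the same dimension. Hence every affine variety has a smooth affine $h$-cover of no larger dimension. Every proper variety has a proper hypercover by smooth proper varieties.

## 3. Descent: proof of Theorem C

Put $T(X)=\mathrm{TR}(X)[1/p]$. Since $\mathrm{TR}(X)$ is $p$-local, the homotopy groups of $T(X)$ are $\mathbb Q$-vector spaces.

**Lemma 3.1.** *$T$ takes Nisnevich squares and abstract blow-up squares of varieties to cartesian squares.*

*Proof.* Consider the localizing invariant
$$T'(\mathcal C)=\mathrm{TR}\big(\mathcal C\otimes\mathrm{Perf}(\mathbb F_p)\big)[1/p],$$
where the tensor product is over the sphere spectrum $\mathbb S$. For a connective ring spectrum $A$, the map $A\otimes_{\mathbb S}\mathbb F_p\to(\pi_0A)\otimes_{\mathbb S}\mathbb F_p$ is an isomorphism on $\pi_0$. By (T2), $T'$ satisfies the hypothesis of (T3).

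For a variety $X$, the $\mathbb F_p$-linear structure on $\mathrm{Perf}(X)$ gives a natural map $T'(X)\to T(X)$. For $X=\operatorname{Spec}R$ it is induced by $R\otimes_{\mathbb S}\mathbb F_p\to R$, so it is an equivalence by (T2). Localizing invariants satisfy Zariski descent, so it is an equivalence for all $X$. ∎

### 3.1. Separating the degrees

The absolute Frobenius commutes with every morphism of $\mathbb F_p$-schemes. Hence $\psi=V\circ\Phi$ is an endomorphism of the presheaf $T$. On $W\Omega^m$, the corresponding operator is
$$V\Phi=p^mVF=p^{m+1}. \tag{3.1}$$

For $n\ge0$, put $\theta_n=\psi-p^{n+1}$ and define
$$E^n=\operatorname{fib}\Big(T\longrightarrow\operatorname{colim}\big(T\xrightarrow{\theta_n}T\xrightarrow{\theta_n}\cdots\big)\Big)[-n].$$
Filtered colimits and fibres of spectra preserve cartesian squares. By Lemma 3.1, $E^n$ satisfies the hypothesis of (D1).

**Lemma 3.2.** *Let $R$ be a commutative $k$-algebra.*

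1. *$\pi_aE^n(R)$ is a natural direct summand of $\pi_{a+n}T(R)$, and it vanishes for $a<0$.*
2. *There is a natural surjection $\epsilon_R\colon\pi_0E^n(R)\to W\Omega^n_R[1/p]$.*
3. *If $R$ is smooth over $k$, then $\epsilon_R$ is bijective and $\pi_aE^n(R)=0$ for $a\ne0$.*

*Proof.* Let $P_\bullet\to R$ be the functorial simplicial resolution by polynomial $\mathbb F_p$-algebras. We first check that
$$|\mathrm{TR}(P_\bullet)|\simeq\mathrm{TR}(R).$$
The analogous statement holds for $\mathrm{THH}$, which commutes with sifted colimits of ring spectra. It then holds for each $\mathrm{TR}^r$ by (2.3). The spectrum $\mathrm{TR}$ is the fibre of an endomorphism of $\prod_r\mathrm{TR}^r$, and each $\mathrm{TR}^r(P_q)$ is connective. Products of simplicial connective spectra commute with realization, because the realization spectral sequence lies in the first quadrant and products of abelian groups are exact. This proves the claim.

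By (T1), we obtain a natural first-quadrant spectral sequence
$$\mathsf E^2_{a,m}=\pi_a\big(W\Omega^m_{P_\bullet}\big)[1/p]\ \Rightarrow\ \pi_{a+m}T(R).$$
The operator $\psi$ acts on it. By (3.1), it acts on row $m$ as the scalar $p^{m+1}$. These scalars are distinct, so the spectral sequence degenerates at $\mathsf E^2$.

Moreover, $\pi_jT(R)$ is killed by $\prod_{m=0}^j(\psi-p^{m+1})$. It is therefore the direct sum of the eigenspaces of $\psi$, and the $p^{m+1}$-eigenspace is $\mathsf E^2_{j-m,m}$. Inverting $\theta_n$ kills the $p^{n+1}$-eigenspace and leaves the others unchanged. Hence
$$\pi_aE^n(R)=\big(\pi_{a+n}T(R)\big)^{\psi=p^{n+1}}=\pi_a\big(W\Omega^n_{P_\bullet}\big)[1/p].$$
This proves (1).

The augmentation $P_\bullet\to R$ defines $\epsilon_R$. It is surjective because $W\Omega^n_{P_0}\to W\Omega^n_R$ is. This proves (2).

If $R$ is smooth, then $\pi_mT(R)=W\Omega^m_R[1/p]$, with $\psi$ acting as $p^{m+1}$. So $E^n(R)$ is $W\Omega^n_R[1/p]$ in degree $0$. By naturality of the maps in (T1) for $P_0\to R$, this identification is $\epsilon_R$. ∎

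### 3.2. Transfers

**Lemma 3.3.** *Let $A\to B$ be a map of commutative $k$-algebras, with $B$ free of finite rank $m\ge1$ over $A$. Put $G=\pi_aE^n$. Then the augmented Čech complex*
$$0\to G(A)\to G(B)\to G(B\otimes_AB)\to\cdots$$
*is exact.*

*Proof.* By Lemma 3.2(1), it suffices to treat $G=\pi_jT$.

Let $Y_q=\operatorname{Spec}B^{\otimes_A(q+1)}$ for $q\ge-1$, and let $\partial_i$ be the face maps. The map $\partial_0\colon Y_q\to Y_{q-1}$ is finite free of rank $m$. Pushforward of perfect complexes along it induces $h\colon G(Y_q)\to G(Y_{q-1})$.

By the projection formula, the functor $\partial_{0*}\partial_0^*$ is the direct sum of $m$ copies of the identity. Thus $h\partial_0^*=m$. Since $\partial_0$ is finite flat, its pushforward commutes with base change. Thus $h\partial_i^*=\partial_{i-1}^*h$ for $i\ge1$.

For the Čech differential $\delta=\sum_i(-1)^i\partial_i^*$, these identities give $h\delta+\delta h=m$. The groups are $\mathbb Q$-vector spaces, so the complex is exact. ∎

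**Lemma 3.4.** *For every variety $X$, we have $\pi_aE^n(X)=0$ for $a>0$. If $X$ is affine, then $E^n(X)$ is concentrated in degree $0$.*

*Proof.* The second statement follows from the first and Lemma 3.2(1). For the first, by (D1) it suffices to show that $G=\pi_aE^n$ has zero cdh sheafification when $a\ne0$.

We apply (D2). Let $O$ be a henselian valuation ring over $k$, let $A\subset O$ be a finitely generated subalgebra, and let $\alpha\in G(A)$. Choose a proper surjection $S\to\operatorname{Spec}A$ with $S$ smooth.

Let $\overline O$ be the integral closure of $O$ in an algebraic closure of its fraction field. It is a valuation ring because $O$ is henselian. The generic point of $\operatorname{Spec}\overline O$ lifts to $S$. By properness, this lift extends to $\operatorname{Spec}\overline O\to S$. Since $\overline O$ is local, the map factors through an affine open $\operatorname{Spec}C\subset S$.

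The $A$-algebra $C$ is finitely generated. Hence its image in $\overline O$ lies in a finite $O$-subalgebra $B$. As a finite torsion-free module over a valuation ring, $B$ is free, of positive rank.

By finite presentation, these data descend. There are a finitely generated algebra $A'$ with $A\subset A'\subset O$, a finite free $A'$-algebra $B'$ of positive rank, and an $A$-algebra map $C\to B'$.

Lemma 3.2(3) gives $G(C)=0$, so $\alpha$ vanishes in $G(B')$. By Lemma 3.3, the map $G(A')\to G(B')$ is injective. Hence $\alpha$ vanishes in $G(A')$, as required. ∎

### 3.3. End of the proof

We first show that $E^n$ is an $h$-sheaf.

By Lemmas 3.3 and 3.4, it satisfies Čech descent for finite free covers of affine varieties. By Zariski descent, it does so for all finite locally free surjections. It is also a cdh sheaf. Both classes of covers are stable under base change, so $E^n$ is a sheaf for the topology they generate.

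That topology is the $h$-topology (compare [BS, Theorem 2.9]). To see this, let $Y\to X$ be a proper surjection. We show by Noetherian induction on $X$ that it is a cover. Using closed covers, we may assume $X$ integral. Choose an integral closed subvariety of $Y$ that is generically finite and surjective over $X$. By Raynaud–Gruson flattening, its strict transform is finite flat over some blow-up of $X$ with nowhere dense centre. The blow-up and its centre form a cdh cover, and the induction hypothesis applies to the centre.

By Lemma 3.4, $E^n$ has no homotopy in positive degrees. A truncated sheaf is hypercomplete, so $E^n$ satisfies descent for all $h$-hypercovers. For the same reason, $\pi_0E^n$ is an $h$-sheaf of abelian groups.

Now let $R$ be finitely generated, and choose a smooth affine $h$-cover $\operatorname{Spec}C\to\operatorname{Spec}R$. The injection
$$\pi_0E^n(R)\hookrightarrow\pi_0E^n(C)\cong W\Omega^n_C[1/p]$$
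factors through the surjection $\epsilon_R$. Hence $\epsilon_R$ is bijective.

The Zariski sheaves $E^n$ and $R\Gamma(-,W\Omega^n)[1/p]$ therefore restrict to the same presheaf of abelian groups on affine varieties. So they are equivalent. This proves Theorem C. ∎

## 4. Finiteness: proof of Theorem A

Let $R$ be finitely generated over $k$. Write
$$N=W\Omega^*_R,\qquad M=\mathcal W\Omega^*_R .$$

**Step 1: a bounded comparison with smooth algebras.** Choose $h$-covers
$$\operatorname{Spec}C_0\to\operatorname{Spec}R,\qquad\operatorname{Spec}C_1\to\operatorname{Spec}(C_0\otimes_RC_0),$$
with $C_0$ and $C_1$ smooth and $\dim C_0\le\dim R$. Let
$$L=\operatorname{eq}\big(W\Omega^*_{C_0}\rightrightarrows W\Omega^*_{C_1}\big).$$
The classical and saturated complexes agree on smooth algebras. Functoriality therefore gives maps
$$N\xrightarrow{\ \gamma\ }M\xrightarrow{\ \rho\ }L.$$
By Theorem C, $\rho\gamma$ becomes an isomorphism after inverting $p$.

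For every $\mathbb F_p$-algebra, $W\Omega^n$ is a limit of groups killed by powers of $p$, so it is derived $p$-complete. Derived $p$-complete groups are closed under kernels and cokernels. Thus in each degree, the kernel and cokernel of $\rho\gamma$ are derived $p$-complete and $p$-power torsion.

Such a group is killed by a single power of $p$ [Bh19]. Only finitely many degrees are nonzero. So there is an integer $e$ with
$$p^e\ker(\rho\gamma)=0,\qquad p^e\operatorname{coker}(\rho\gamma)=0. \tag{4.1}$$

**Step 2: a dense subgroup with bounded denominators.** Put
$$M_0=\{x\in M:\ p^sx\in\gamma(N)\text{ for some }s\ge0\}.$$

We claim that $M_0\to\mathcal W_1M$ is surjective. By (2.2), each class in $\mathcal W_1M$ has a representative $x$ such that some $F^sx$ lies in the image of $\Omega^*_{W(R_{\rm red})}$. That image lies in $\gamma(N)$, because $W(R)\to W(R_{\rm red})$ is surjective. Since $\gamma$ commutes with $V$, we get $p^sx=V^sF^sx\in\gamma(N)$.

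We also claim that
$$p^eM_0\subset\gamma(N). \tag{4.2}$$
Let $x\in M_0$. By (4.1), there is $y\in N$ with $\rho\gamma(y)=p^e\rho(x)$. Put $z=p^ex-\gamma(y)$. Then $z\in M_0$ and $\rho(z)=0$. Write $p^sz=\gamma(y')$. Then $y'\in\ker(\rho\gamma)$, so $p^{s+e}z=0$. As $M$ is $p$-torsion-free, $z=0$. This proves (4.2).

**Step 3: proof of (1).** By (2.1), both $V^r\mathrm{Fil}^1M$ and $dV^r\mathrm{Fil}^1M$ lie in $\mathrm{Fil}^{r+1}M$. Since $M_0\to\mathcal W_1M$ is surjective, successive approximation writes any $x\in M^n$ as
$$x=\sum_{r\ge0}\big(V^ra_r+dV^rb_r\big),\qquad a_r\in M_0^n,\quad b_r\in M_0^{n-1}.$$

By (4.2), choose $\tilde a_r,\tilde b_r\in N$ with $\gamma(\tilde a_r)=p^ea_r$ and $\gamma(\tilde b_r)=p^eb_r$. The series
$$y=\sum_{r\ge0}\big(V^r\tilde a_r+dV^r\tilde b_r\big)$$
converges in $N^n$. The elements $\gamma(y)$ and $p^ex$ agree in every $\mathcal W_rM$, so they are equal. Thus
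$$p^eM\subset\gamma(N). \tag{4.3}$$
Also $\ker\gamma\subset\ker(\rho\gamma)$ is killed by $p^e$. This proves (1).

**Step 4: proof of (2).** We need the following standard property of saturated complexes.

**Lemma 4.1.** *Multiplication by $p^e$ induces an injection $\mathcal W_rM\hookrightarrow\mathcal W_{r+e}M$.*

*Proof.* The map is well defined because $p^eV^r=V^{r+e}F^e$. Suppose that
$$p^ex=V^{r+e}a+dV^{r+e}b.$$
Applying $F^{r+e}$ shows that $db\in p^eM$. Applying $F^{r+e}d$ shows that $da\in p^eM$. By (2.1), we can write $a=F^ea'$ and $b=F^eb'$. Then $p^ex=p^e(V^ra'+dV^rb')$. Cancelling $p^e$ gives $x\in\mathrm{Fil}^rM$. ∎

The injection of Lemma 4.1 is $W_{r+e}(R)$-linear. By (4.3), it gives an embedding
$$\mathcal W_r\Omega^n_R\ \hookrightarrow\ \operatorname{im}\big(W_{r+e}\Omega^n_R\to\mathcal W_{r+e}\Omega^n_R\big).$$
The target is a finite module over the Noetherian ring $W_{r+e}(R)$. Hence $\mathcal W_r\Omega^n_R$ is finitely generated.

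Finally, suppose $n>\dim R$. Then $L^n=0$, so $N^n$ is torsion by (4.1). By (4.3), $M^n$ is torsion as well, and therefore zero. This proves Theorem A. ∎

## 5. Proper varieties: proof of Theorem B

We use the following facts about rigid cohomology.

**(R1)** Rigid cohomology satisfies descent for proper hypercovers (Tsuzuki [Ts]).

**(R2)** For smooth proper $S$, there is a functorial, Frobenius-equivariant isomorphism
$$R\Gamma_{\rm rig}(S/K)\simeq R\Gamma(S,W\Omega^\bullet_S)[1/p]$$
([Be97, Proposition 1.9] and [Il79, II.1.4]). It extends to simplicial smooth proper varieties; see [Na].

**(R3)** For smooth proper $S$, the space $H^i(S,W\Omega^j_S)[1/p]$ with the operator $\Phi$ is a finite-dimensional $F$-isocrystal with slopes in $[j,j+1)$ [Il79, II.3.2 and II.3.5].

**Proof of (1).** Choose a finite affine cover of $X$. The total alternating Čech complex $C$ of $\mathcal W\Omega^\bullet_X$ computes $R\Gamma_{\rm sat}(X)$. By Theorem A(2), it is bounded. Its terms are $p$-torsion-free and derived $p$-complete. By §2.2,
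$$C\otimes^L_Wk=C/p\simeq R\Gamma(X,\mathcal W_1\Omega^\bullet_X).$$

By Theorem A(2), the sheaves $\mathcal W_1\Omega^n_X$ are coherent and vanish for $n>\dim X$. Since $X$ is proper, $C/p$ has finite-dimensional cohomology, concentrated in degrees $[0,2\dim X]$. A derived $p$-complete complex of $W$-modules with perfect reduction modulo $p$ is perfect, with the same Tor-amplitude. This proves (1).

**Proof of (2).** Theorem A(1), applied to a finite affine cover, gives
$$R\Gamma(X,W\Omega^j_X)[1/p]\simeq R\Gamma(X,\mathcal W\Omega^j_X)[1/p], \tag{5.1}$$
and likewise for the total complexes.

Choose a proper hypercover $S_\bullet\to X$ by smooth proper varieties. Theorem C gives descent for each $W\Omega^j[1/p]$. It therefore gives descent for the total complex, since only finitely many $j$ contribute to each cohomological degree. Combining this with (R2) and (R1), we obtain
$$R\Gamma_{\rm sat}(X)[1/p]\simeq R\Gamma(S_\bullet,W\Omega^\bullet)[1/p]\simeq R\Gamma_{\rm rig}(S_\bullet/K)\simeq R\Gamma_{\rm rig}(X/K).$$

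All these maps commute with Frobenius. Such hypercovers form a cofiltered category up to simplicial homotopy, and every morphism of proper varieties is covered by a morphism of such hypercovers. Hence the isomorphism is independent of $S_\bullet$ and functorial in $X$.

**Proof of (3).** The first isomorphism is (5.1). Theorem C gives a $\Phi$-equivariant first-quadrant spectral sequence
$$H^b(S_a,W\Omega^j)[1/p]\Rightarrow H^{a+b}(X,W\Omega^j_X)[1/p].$$
By (R3), its abutment is a finite-dimensional $F$-isocrystal with slopes in $[j,j+1)$.

Now consider the spectral sequence given by (2):
$$\mathsf E_1^{j,i}=H^i(X,W\Omega^j_X)[1/p]\Rightarrow H^{i+j}_{\rm rig}(X/K).$$
Different columns have disjoint sets of slopes, so it degenerates at $\mathsf E_1$. Its $j$-th column is therefore the part of the abutment with slopes in $[j,j+1)$.

**Proof of (4).** The fibre is perfect by (1). We have
$$R\Gamma_{{\rm rig},c}(U/K)=\operatorname{fib}\big(R\Gamma_{\rm rig}(X/K)\to R\Gamma_{\rm rig}(Z/K)\big).$$
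Carry out the construction in (2) with compatible hypercovers of $Z$ and $X$, and take fibres. This gives the relative form of (2).

By (3) and the long exact sequence, the cohomology of
$$\operatorname{fib}\big(R\Gamma(X,W\Omega^j_X)\to R\Gamma(Z,W\Omega^j_Z)\big)[1/p]$$
is finite-dimensional, with slopes in $[j,j+1)$. The degeneration argument of (3) now applies unchanged. ∎

## 6. Consequences

### 6.1. Grauert–Riemenschneider vanishing in all degrees

**Corollary 6.1.** *Let $X$ be an affine variety. Let $f\colon Y\to X$ be proper and an isomorphism outside a closed subscheme $Z$, and put $D=f^{-1}(Z)$. For all $n\ge0$ and $i>0$, restriction gives an isomorphism*
$$H^i(Y,W\Omega^n_Y)[1/p]\cong H^i(D,W\Omega^n_D)[1/p].$$
*In particular, the left side vanishes when $n>\dim D$.*

*Proof.* By §3, the functor $R\Gamma(-,W\Omega^n)[1/p]$ takes this abstract blow-up square to a cartesian square. The affine varieties $X$ and $Z$ have no higher cohomology, which gives the isomorphism. The vanishing follows from Theorem A applied to $D$. ∎

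The case $n=0$ is in [BBE]. For a resolution $Y\to X$ and $n=\dim Y$, this recovers the rational Witt vector form of Grauert–Riemenschneider vanishing proved by Baudin [Ba].

### 6.2. Newton above Hodge

By Theorem A, every proper variety $X$ has finite Hodge numbers
$$h^{a,b}=\dim_kH^b(X,\mathcal W_1\Omega^a_X).$$
For smooth $X$ these are the usual ones.

**Corollary 6.2.** *Let $X$ be proper, and let $\lambda_1,\dots,\lambda_t$ be the slopes of $H^m_{\rm rig}(X/K)$, with multiplicity. For every integer $c\ge0$,*
$$\sum_\nu\max(c-\lambda_\nu,0)\ \le\ \sum_{a<c}(c-a)\,h^{a,m-a}.$$
*Thus the Newton polygon lies on or above the polygon that has slope $a$ with multiplicity $h^{a,m-a}$.*

*Proof.* Theorem B lets us use Nygaard's argument [Ny]. Put $M=\mathcal W\Omega^\bullet_X$. Let $\mathcal N^c\subset M$ be the subcomplex equal to $p^{c-a-1}VM^a$ in degrees $a<c$ and to $M^a$ in degrees $a\ge c$.

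We have $\Phi=p^aF$ in degree $a$, so $\Phi$ is divisible by $p^c$ on $\mathcal N^c$. By (2.1), the map $\Phi/p^c$ identifies $\mathcal N^c/\mathcal N^{c+1}$ semilinearly with $\tau^{\le c}(M/p)$. The cohomology sheaves of the latter are $\mathcal W_1\Omega^a_X$ for $a\le c$. Hence
$$\operatorname{length}H^m(X,M/\mathcal N^c)\le\sum_{a<c}(c-a)h^{a,m-a}.$$

By Theorem B, $H=H^m(X,M)/\text{torsion}$ is a $\Phi$-stable lattice in $H^m_{\rm rig}(X/K)$. The image of $H^m(X,\mathcal N^c)$ lies in $H'=H\cap\Phi^{-1}(p^cH)$. So the length of $H/H'$ satisfies the same bound.

If $p^{e_1},\dots,p^{e_t}$ are the elementary divisors of $\Phi$ on $H$, this length is $\sum_\nu\max(c-e_\nu,0)$. It is at least $\sum_\nu\max(c-\lambda_\nu,0)$ by Mazur's inequality for $F$-crystals [Ka, Theorem 1.4.1]. ∎

### 6.3. The Künneth formula

**Corollary 6.3.** *For proper varieties $X$ and $Y$, the cup product is an isomorphism*
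$$R\Gamma_{\rm sat}(X)\otimes^L_WR\Gamma_{\rm sat}(Y)\simeq R\Gamma_{\rm sat}(X\times_kY).$$

*Proof.* Both sides are perfect by Theorem B, so it suffices to work modulo $p$. By Zariski descent, the statement modulo $p$ reduces to the case of two finitely generated $k$-algebras $R$ and $R'$.

Put $Q=\mathcal W\Omega^*_R\otimes_W\mathcal W\Omega^*_{R'}$. This is a $p$-torsion-free Dieudonné algebra. The functors $\mathcal W\Omega$ and $\mathcal W\mathrm{Sat}$ are left adjoints [BLM, §§3.5 and 4.1], so
$$\mathcal W\Omega^*_{R\otimes_kR'}=\mathcal W\mathrm{Sat}(Q).$$

The décalage functor $L\eta_p$ is symmetric monoidal over $W$ [BMS, Proposition 6.8]. Both factors of $Q$ are saturated, so the Frobenius map $Q\to\eta_pQ$ is a quasi-isomorphism. Hence so is $Q\to\mathrm{Sat}(Q)=\varinjlim_s\eta_p^sQ$. By §2.2, completion does not change cohomology modulo $p$. ∎
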